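\documentclass[a4paper,oneside,leqno,10pt]{article}

\usepackage[margin=2.7cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\alph*),itemsep=2pt,topsep=3pt}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\HM}{\mathscr{H}}
\newcommand{\LM}{\mathscr{L}}
\newcommand{\cnt}[1]{\mathscr{C}^{#1}}
\newcommand{\sphere}{\mathbb{S}^{n}}
\newcommand{\oball}[2]{\mathbf{U}(#1,#2)}
\newcommand{\cball}[2]{\mathbf{B}(#1,#2)}
\newcommand{\density}{\boldsymbol{\Theta}}
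\newcommand{\unitvol}{\boldsymbol{\alpha}(n)}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\uD}{\mathrm{D}}
\newcommand{\rb}{\partial^{*}}
\newcommand{\without}{\smallsetminus}
\newcommand{\restrict}{\mathbin{\llcorner}}
\newcommand{\symdiff}{\mathbin{\triangle}}
\newcommand{\flux}{\mathbf{a}}
\newcommand{\cyl}{\mathbf{C}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Clos}{Clos}
\newcommand{\nsubsection}[1]{\subsection*{#1}\addcontentsline{toc}{subsection}{#1}}

\title{The Gibbs--Thomson Law\\ for Limits of Anisotropic Interfaces\\
and Mullins--Sekerka Flow in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\begin{abstract}
Suppose $\phi$ is a uniformly convex $\cnt{2}$-norm on $\R^{n+1}$ and $E_j$ are smooth sets with
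uniformly bounded perimeters whose mean $\phi$-curvatures are given by continuous ambient
functions~$u_j$. We prove that if $E_j \to E$ and $u_j \to u$ weakly in $W^{1,1}$, then the reduced
boundary of $E$ is $\cnt{2}$-rectifiable and its mean $\phi$-curvature equals $u$ almost everywhere,
even if perimeter is lost in the limit. By work of Sch\"atzle this was known for the Euclidean norm
and weak convergence in $W^{1,p}$ with $p > (n+1)/2$. We deduce that the Mullins--Sekerka flow has
global weak solutions satisfying the Gibbs--Thomson law pointwise, for every such norm and in every
dimension, with no hypothesis on convergence of the energies. This extends R\"oger's existence
theorem for the Euclidean norm in~$\R^3$.
\end{abstract}

\paragraph*{\small MSC-classes 2020:}{49Q20, 35R35, 53E10, 80A22}

\section{Introduction}

In~\cite{KS} Kolasi\'nski and Santilli study codimension-one integral varifolds with bounded
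anisotropic mean curvature. On the unit-density layer they identify the curvature defined by the
first variation with that of the $\cnt{2}$-hypersurfaces covering the varifold. Their method is to
\emph{straighten} the anisotropy at one point at a time, by a linear map which fixes the tangent
plane and takes the normal $\nu$ to the direction of $\nabla\phi(\nu)$. The present paper studies
a related question from the theory of phase transitions. The \emph{Gibbs--Thomson law} says
that the mean $\phi$-curvature $H_\phi$ of an interface equals an ambient potential~$u$. Does it
survive a limit in which several sheets of the interface collapse onto each other? We show that it
does.

\begin{theorem}
\label{main:limit}
Suppose $\phi$ is a uniformly convex $\cnt{2}$-norm on $\R^{n+1}$, $\Omega \subseteq \R^{n+1}$ is
open, $(E_j,u_j)$ are Gibbs--Thomson pairs in $\Omega$ (cf.~\ref{def:pair}), and
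\begin{gather*}
\sup\nolimits_j \HM^n(\Omega \cap \partial E_j) < \infty \,, \qquad
\chi_{E_j} \to \chi_E \text{ in $L^1_{\mathrm{loc}}(\Omega)$} \,, \qquad
u_j \to u \text{ weakly in $W^{1,1}(\Omega)$} \,.
\end{gather*}
Then the following statements hold.
\begin{enumerate}
\item\label{main:a} The reduced boundary $\rb E$ is $(\HM^n,n)$~rectifiable of class $\cnt{2}$.
\item\label{main:b} $H_\phi(E,a) = u(a)$ for $\HM^n$ almost all $a \in \rb E$.
\item\label{main:c} If $\mu$ is the weak limit of a subsequence of $\HM^n \restrict \rb E_j$, then
$\density^n(\mu,a) = 1$ for $\HM^n$ almost all $a \in \rb E$ with $u(a) \ne 0$.
\end{enumerate}
\end{theorem}

Here $H_\phi(E,\cdot)$ is computed on the $\cnt{2}$-hypersurfaces provided by~\ref{main:a}. An open
set with $\cnt{2}$~boundary of finite area, together with a continuous $W^{1,1}$ function which
agrees with its mean $\phi$-curvature on the boundary, is a Gibbs--Thomson pair. The definition also
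admits the possibly singular minimisers which arise in time discretisations.

For the Euclidean norm and weak convergence in $W^{1,p}$ with $p > (n+1)/2$ these conclusions are
due to Sch\"atzle~\cite{Sch01}; see also~\cite{Sch04}. His proof starts from a monotonicity formula,
which bounds the density ratios of the interfaces and thereby puts the traces of $u_j$ in $L^s$ for
some $s > n$. Both of his restrictions enter at this step; regarding the norm see~\cite{All74}.
Theorem~\ref{main:limit} covers all $p > 1$, and its hypothesis cannot be relaxed to boundedness
in~$W^{1,1}$. Indeed, let every $E_j$ be the Euclidean unit ball and
$u_j = n\,(1 - j \dist(\cdot,\sphere))^+$; then $u_j$ is bounded in $W^{1,1}$ and tends to $0$
in~$L^1$.

Our motivation is the \emph{Mullins--Sekerka flow}, in which a set $E(t)$ and a potential $u(t)$
evolve by $\partial_t \chi_E = \Delta u$ and $H_\phi(E,\cdot) = u$. The energy controls $u(t)$ only
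in $W^{1,2}$, so Sch\"atzle's theorem applies only to isotropic surface tension in ambient dimension
at most three. We remove both limitations. The $\phi$-perimeter $\Per_\phi$ and the matrix $B_\phi$
are defined in~\ref{mr:norm} and~\ref{mr:curvature}.

\begin{theorem}
\label{main:flow}
Suppose $\phi$ is a uniformly convex $\cnt{2}$-norm on $\R^{n+1}$, $\Omega \subseteq \R^{n+1}$ is a
bounded connected open set with Lipschitz boundary, and $E_0 \subseteq \Omega$ is a set of finite
perimeter with $0 < \LM^{n+1}(E_0) < \LM^{n+1}(\Omega)$.

Then there exist $u \in L^2_{\mathrm{loc}}([0,\infty); W^{1,2}(\Omega))$ and sets of finite
perimeter $E(t) \subseteq \Omega$, of constant volume and continuous in $L^1$ with respect to
$t \ge 0$, such that $E(0) = E_0$ and the following statements hold.
\begin{enumerate}
\item\label{flow:a} For every compactly supported $\zeta \in \cnt{\infty}([0,\infty) \times \R^{n+1})$,
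\[
\int_{E_0} \zeta(0,\cdot) + \int_0^\infty \!\! \int_{E(t)} \partial_t \zeta
= \int_0^\infty \!\! \int_\Omega \nabla u \bullet \nabla \zeta \,.
\]
\item\label{flow:b} For almost all $t$ the set $\rb E(t)$ is $(\HM^n,n)$~rectifiable of class
$\cnt{2}$ and $H_\phi(E(t),\cdot) = u(t)$ holds $\HM^n$ almost everywhere on $\rb E(t)$.
\item\label{flow:c} For almost all $t$ there is a Radon measure $V_t$ over $\Omega \times \sphere$
such that
\begin{gather*}
\int g \bullet \nu \ud V_t = \int_{E(t)} \dive g \,, \quad
\int B_\phi(\nu) \bullet \uD g \ud V_t = \int_{E(t)} \dive (u(t) g)
\quad \text{for $g \in \cnt{1}_c(\Omega,\R^{n+1})$} \,, \\
\Per_\phi(E(t)) \le \int \phi(\nu) \ud V_t
\le \Per_\phi(E_0) - \frac12 \int_0^t \!\! \int_\Omega |\nabla u|^2 \,.
\end{gather*}
\end{enumerate}
\end{theorem}

The solutions are limits of the implicit time discretisation of Luckhaus and
Sturzenhecker~\cite{LS95}, who passed to the limit under the assumption that no perimeter is lost.
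R\"oger~\cite{Rog05} dispensed with this assumption for the Euclidean norm in $\R^3$, and Hensel and
Stinson~\cite{HS24} added a sharp dissipation inequality and contact angles in dimensions two and
three. Both works rest on~\cite{Sch01}. Chen's isotropic varifold solutions~\cite{Che96} exist in all
dimensions, but they satisfy the Gibbs--Thomson law only in a form similar to~\ref{flow:c}, which
involves an unknown multiplicity. Anisotropic surface tension is treated in~\cite{GS11,Kra11} for
the Stefan problem, where a positive heat capacity makes it possible to exclude loss of perimeter by
the method of~\cite{Luc90}. The main assertion of Theorem~\ref{main:flow} is~\ref{flow:b}. To our
knowledge it is new for the Euclidean norm when $n \ge 3$, and for general $\phi$ already in the
physical case $n = 2$.

The difficulty in Theorem~\ref{main:limit} is that we have no bound on
$\int_{\partial E_j} |u_j| \ud \HM^n$. Thus the first variation of the limit varifold is not known to
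be a measure, and Menne's theorem~\cite{Men13} is unavailable even for the Euclidean norm. We avoid
this integral by two observations. First, a suitable nonnegative isotropic stress can be added to
that of $\partial E_j$ so that the divergence of the sum is controlled by $|\nabla u_j|$;
cf.~\ref{lem:pressure}. The anisotropic isoperimetric inequality then shows that near a typical
point of $\rb E$ very little area lies away from the tangent plane. Second, the \emph{uppermost
sheet} of $E_j$, which Sch\"atzle treats as a viscosity subsolution, is a distributional subsolution
whose right hand side involves only one value of $u_j$ on each vertical line; cf.~\ref{lem:sheet}.
Such values are controlled by the fundamental theorem of calculus.

A linear normalisation, which includes the straightening of~\cite{KS}, turns the equation of the
uppermost sheet into a small perturbation of Laplace's equation. A penalised problem lets us replace most of that
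sheet by a $W^{2,n+1}$ graph obeying a one-sided curvature bound, and gives
\ref{main:limit}\ref{main:a} and~\ref{main:b}; cf.~\ref{thm:density}. Along a
$\cnt{2}$-hypersurface the field $\nabla\phi(\nu)$ provides, as in~\cite{KS}, the variations needed to prove the identity
$\density^n(\mu,\cdot) H_\phi = u$, and gives \ref{main:limit}\ref{main:c};
cf.~\ref{thm:locality}.

Concerning the scope of the results, in its range of exponents Sch\"atzle's theorem allows arbitrary
sets of finite perimeter in place of our pairs, and it also shows that the limit varifold is
integral. We ask for some qualitative regularity of each $E_j$ and make no statement about the limit
varifold away from $\rb E$. In~\ref{main:flow} we do not discuss the contact angle
at~$\partial\Omega$.

\section{Preliminaries}

\nsubsection{Notation}

\begin{miniremark}
\label{mr:notation}
Throughout, $n \ge 1$. Our notation is mostly that of~\cite{Fed69}, and for sets of finite perimeter
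that of~\cite{AFP}. Open and closed balls are $\oball ar$ and $\cball ar$, and $\unitvol$ is the
volume of the unit ball of~$\R^n$. The symbol $\bullet$ denotes the inner product of vectors and of
matrices, $(v \otimes w) x = (w \bullet x) v$, and the divergence of a matrix field is taken row by
row. The total mass of a (vector) measure $\lambda$ is $\mass(\lambda)$ and its variation measure is
$\|\lambda\|$. Integrals with no indicated measure are Lebesgue integrals. Unless stated otherwise,
$C$ and $c$ are positive constants depending only on $n$ and $\phi$ which may change from line to
line.

We use two standard facts. If $\mu$ is a Radon measure and $S$ is a Borel set with $\mu(S) = 0$, then
\begin{equation}
\label{eq:zero-density}
\density^n(\mu,a) = 0 \quad \text{for $\HM^n$ almost all $a \in S$} \,;
\end{equation}
cf.~\cite[2.10.19]{Fed69}. If $u \in W^{1,1}(\Omega)$, then $\HM^n$ almost every $a \in \Omega$ is a
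Lebesgue point of $u$, and on each $\cnt{1}$-hypersurface the Lebesgue value $u(a)$ agrees almost
everywhere with the trace of~$u$; cf.~\cite[3.77, 3.78]{AFP}.
\end{miniremark}

\begin{miniremark}
\label{mr:norm}
We fix a norm $\phi$ on $\R^{n+1}$, of class $\cnt{2}$ away from the origin, such that
$\uD^2\phi(\nu)(v,v) > 0$ for $\nu \in \sphere$ and $0 \ne v \perp \nu$. For $\nu, e \in \sphere$ set
\[
B_\phi(\nu) = \phi(\nu) \mathbf{1} - \nu \otimes \nabla\phi(\nu) \,, \qquad
\tau(\nu,e) = \min\{ |\nu - e|, |\nu + e| \} \,.
\]
The map $B_\phi$ is even and Lipschitzian, $B_\phi(e) e = 0$, and $B_\phi(e)^* \nabla\phi(e) = 0$.
Uniform convexity gives $|\nabla\phi(e) \bullet \nu| \le \phi(\nu) - c\,\tau(\nu,e)^2$. Consequently
(cf.~\cite[3.2]{All86} and~\cite[3.2]{KS})
\begin{gather}
\label{eq:tilt-upper}
|B_\phi(\nu) e| + |B_\phi(\nu)^* \nabla\phi(e)| \le C \,\tau(\nu,e) \,, \\
\label{eq:tilt-lower}
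\nabla\phi(e) \bullet B_\phi(\nu) e
= \phi(\nu)\phi(e) - (\nabla\phi(e) \bullet \nu)(\nabla\phi(\nu) \bullet e)
\ge c \,\tau(\nu,e)^2 \,.
\end{gather}
\end{miniremark}

\nsubsection{Sets and their mean curvature}

\begin{miniremark}
\label{mr:curvature}
If $d$ is a $\cnt{2}$ function with $\nabla d \ne 0$, we write
$H_\phi[d] = \dive(\nabla\phi \circ \nabla d)$. On $M = \{ d = 0 \}$ this depends only on $M$ and
its normal $\nabla d/|\nabla d|$, and is the \emph{mean $\phi$-curvature} of~$M$.

Let $E$ have finite perimeter in $\Omega$. We denote by $\rb E$ its reduced boundary in $\Omega$, by
$\nu_E$ its exterior normal, and we set $\Per_\phi(E) = \int_{\rb E} \phi(\nu_E) \ud \HM^n$. A set of
finite $\HM^n$ measure is \emph{$(\HM^n,n)$~rectifiable of class $\cnt{2}$} if countably many
$\cnt{2}$-hypersurfaces cover $\HM^n$ almost all of it. Let $R(E)$ be a Borel subset of $\rb E$ with
this property and of maximal measure; it contains almost all of any other such subset. For a
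$\cnt{2}$-hypersurface $M$ and almost all $a \in M \cap R(E)$ we let $H_\phi(E,a)$ be the mean
$\phi$-curvature of $M$ at $a$ with respect to $\nu_E(a)$. This defines $H_\phi(E,\cdot)$ almost
everywhere on $R(E)$, because two $\cnt{2}$-hypersurfaces agree to second order at almost all points
of their intersection.
\end{miniremark}

\begin{definition}
\label{def:pair}
We call $(E,u)$ a \emph{Gibbs--Thomson pair} in $\Omega$ if $u \in W^{1,1}(\Omega)$ is continuous,
$E \subseteq \Omega$ is an open set of finite perimeter in $\Omega$, and the following conditions
hold.
\begin{enumerate}
\item\label{pair:a} $\Omega \cap \partial E = \Omega \cap \Clos \rb E$ and
$\HM^n(\Omega \cap \partial E \without \rb E) = 0$.
\item\label{pair:b} $\int_{\rb E} B_\phi(\nu_E) \bullet \uD g \ud \HM^n = \int_E \dive(ug)$ for
$g \in \cnt{1}_c(\Omega,\R^{n+1})$.
\item\label{pair:c} If $d$ is of class $\cnt{2}$ near $a \in \Omega \cap \partial E$, $d(a) = 0$,
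$\nabla d(a) \ne 0$, and $d \le 0$ on $E$ near $a$, then $H_\phi[d](a) \le u(a)$. The same holds
with $(\Omega \without \Clos E, -u)$ in place of $(E,u)$.
\end{enumerate}
\end{definition}

\begin{remark}
\label{rem:pair}
Condition~\ref{pair:b} says that $E$ is stationary for $\Per_\phi(E) - \int_E u$. If $E$ has
$\cnt{2}$~boundary, then \ref{pair:b} and~\ref{pair:c} are each equivalent to
$H_\phi(E,\cdot) = u$. If $(E,u)$ is a Gibbs--Thomson pair, then so are
$(\Omega \without \Clos E,-u)$ and, in $r^{-1}\Omega$, the pair $(r^{-1}E, r\,u(r\,\cdot))$.
\end{remark}

\nsubsection{Straightening}

\begin{miniremark}
\label{mr:linear}
Let $\varphi$ be a linear automorphism of $\R^{n+1}$ and put $\phi' = \phi \circ (\varphi^{-1})^*$,
$E' = \varphi^{-1}[E]$, and $u' = u \circ \varphi$. Since
$\nabla\phi' \circ \nabla(d \circ \varphi) = \varphi^{-1} \circ \nabla\phi \circ \nabla d \circ \varphi$,
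we have
\[
H_{\phi'}[d \circ \varphi] = H_\phi[d] \circ \varphi \,, \qquad
\Per_\phi(E) - \int_E u = |\det\varphi| \Bigl( \Per_{\phi'}(E') - \int_{E'} u' \Bigr) \,.
\]
Hence $\varphi^{-1}$ takes Gibbs--Thomson pairs for $\phi$ to Gibbs--Thomson pairs for $\phi'$.
\end{miniremark}

\begin{miniremark}
\label{mr:straight}
Write points of $\R^{n+1}$ as $(x,z) \in \R^n \times \R$, and let $e = (0,1)$ and $T = e^\perp$. We
say that $\phi$ is \emph{straight} if
\[
\phi(e) = 1 \,, \quad \nabla\phi(e) = e \,, \quad \uD^2\phi(e)(v,v) = |v|^2 \text{ for $v \in T$} \,.
\]
This can always be achieved by a linear map preserving $\{ z < 0 \}$. Namely, the map
of~\cite[5.1]{KS},
\[
\varphi_T(x,z) = (x,0) + z\, \nabla\phi(e)/\phi(e) \,,
\]
satisfies $\varphi_T^* e = e$ and $\varphi_T^{-1} \nabla\phi(e) = \phi(e) e$. The corresponding norm
$\phi'$ therefore has gradient $\phi(e) e$ at $e$. It becomes straight under the further map
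$(x,z) \mapsto (Sx, \phi(e) z)$, where $S$ is the positive square root of the restriction of
$\phi(e) \uD^2\phi'(e)$ to $T$.
\end{miniremark}

\nsubsection{The limit and its good points}

\begin{miniremark}
\label{mr:setup}
Suppose $E_j$, $u_j$, $E$, and $u$ are as in~\ref{main:limit}. Let $\mu_j = \HM^n \restrict \rb E_j$
and let $V_j$ be its image under $x \mapsto (x,\nu_{E_j}(x))$. After passing to a subsequence we
have, weakly as Radon measures,
\[
V_j \to V \,, \qquad \mu_j \to \mu \,, \qquad |\nabla u_j| \LM^{n+1} \to \gamma \,,
\]
where $\mu$ is the projection of $V$ onto $\Omega$. Clearly $\HM^n \restrict \rb E \le \mu$ and
$|\nabla u| \LM^{n+1} \le \gamma$. Moreover $u_j \to u$ in $L^1_{\mathrm{loc}}$, and the $\nabla u_j$
are equi-integrable by the Dunford--Pettis theorem. Hence $\gamma \ll \LM^{n+1}$ and
\begin{equation}
\label{eq:limit}
\int g \bullet \nu \ud V = \int_E \dive g \,, \quad
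\int B_\phi(\nu) \bullet \uD g \ud V = \int_E \dive(ug)
\quad \text{for $g \in \cnt{1}_c(\Omega,\R^{n+1})$} \,.
\end{equation}
\end{miniremark}

\begin{definition}
\label{def:good}
Suppose~\ref{mr:setup} holds and $M \subseteq \Omega$ is an embedded $\cnt{1}$-hypersurface with a
continuous unit normal~$\nu_M$. Put $M_E = M \cap \rb E \cap \{ \nu_E = \nu_M \}$. A point $a \in M$
is \emph{good for $M$} if, as $r \to 0^+$,
\begin{gather*}
\mu(\cball ar \without M) + \HM^n(\cball ar \cap M \without M_E) = o(r^n) \,, \\
\LM^{n+1}\bigl( \cball ar \cap (E \symdiff \{ x : (x-a) \bullet \nu_M(a) < 0 \}) \bigr) = o(r^{n+1}) \,, \\
\mathcal{D}(r) := \int_{\cball ar} |u - u(a)| + r\, \gamma(\cball ar) = o(r^{n+1}) \,.
\end{gather*}
\end{definition}

\begin{remark}
\label{rem:good}
By~\ref{mr:notation} and De~Giorgi's structure theorem, almost every $a \in M_E$ is good for $M$, and
almost all of $\rb E$ is covered by countably many sets $M_E$. A linear change of variables as
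in~\ref{mr:linear} distorts $\mu$ and $\gamma$ by bounded factors, so it takes good points to good
points.
\end{remark}

\section{An isoperimetric inequality for diffuse surfaces}

\begin{miniremark}
\label{mr:K}
Let $\mathcal{K}$ be the convex hull of $\{ B_\phi(\nu)/\phi(\nu) : \nu \in \sphere \}$. It is
compact, and all its elements have trace~$n$. If $A \in \mathcal{K}$, $e \in \sphere$, and $Ae = 0$,
then~\eqref{eq:tilt-lower} shows that only $\nu = \pm e$ occur in a convex combination
representing~$A$. Thus (cf.~\cite[Theorem~1.3]{DDG18})
\begin{equation}
\label{eq:rank}
\dim \ker A \le 1 \quad \text{for $A \in \mathcal{K}$} \,.
\end{equation}
On the boundary of the Wulff shape $W = \{ x : x \bullet \nu \le \phi(\nu) \text{ for all $\nu$} \}$
we have $x = \nabla\phi(\nu_W(x))$. The divergence theorem gives
$\int_{\partial W} B_\phi(\nu_W) \ud \HM^n = n \LM^{n+1}(W) \mathbf{1}$ and
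$\Per_\phi(W) = (n+1) \LM^{n+1}(W)$; hence $A_0 = \frac{n}{n+1} \mathbf{1}$ belongs
to~$\mathcal{K}$.
\end{miniremark}

\begin{lemma}
\label{lem:isoperimetric}
For every $\varepsilon > 0$ there is $\Gamma < \infty$ with the following property. Suppose $m$ is a
Radon measure over $\R^{n+1}$ with compact support, $A : \R^{n+1} \to \mathcal{K}$ is a Borel map,
$\lambda = \dive(Am)$ is a finite measure, and $S$ is a countably $(\HM^n,n)$~rectifiable Borel set
with $\HM^n \restrict S \le m$. Then
\[
\HM^n(S) \le \varepsilon\, \mass(m) + \Gamma\, \mass(m)^{1/n} \mass(\lambda) \,.
\]
\end{lemma}

\begin{proof}
Assume $m \ne 0$; then $\lambda \ne 0$, because $n \mass(m) = -\int x \bullet \mathrm{d}\lambda$. Let
$R > 0$, $N = \mass(m) + R\,\mass(\lambda)$, and $G_t(x) = (4\pi t)^{-(n+1)/2} \exp(-|x|^2/4t)$. For
$0 < t \le R^2$ define
\begin{gather*}
k = G_t * \|\lambda\| \,, \quad
\rho = G_t * m + \sqrt{t}\, k \,, \quad
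\sigma = G_t * (Am) + \sqrt{t}\, k A_0 \,, \\
\bar A = \sigma/\rho \in \mathcal{K} \,, \qquad
\ell = \log\bigl( \sqrt{t}\, \rho\, R^n / N \bigr) \,.
\end{gather*}
At positive times $\rho$ has Gaussian decay and the derivatives of $\ell$ and $\bar A$ grow at most
polynomially, which justifies the integrations by parts below. With $s = k/(2\sqrt t)$ we have
\[
(\partial_t - \Delta)\rho = s \,, \quad (\partial_t - \Delta)\sigma = s A_0 \,, \quad
\int_0^{R^2} \!\!\! \int s = R\,\mass(\lambda) \,, \quad \int \rho \le N \,.
\]
Since $\rho \exp(|x|^2/4t)$ is logarithmically convex in $x$, we also have
$\uD^2 \ell \ge -\mathbf{1}/(2t)$.

\emph{Step 1. We show that}
\begin{equation}
\label{eq:dissipation}
\int_0^{R^2} \mathcal{I}(t) \ud t \le CN \,, \quad \text{\emph{where}} \quad
\mathcal{I}(t) = \int \rho \bigl( |\uD \bar A|^2 + |\bar A \nabla \ell|^2 \bigr) \,.
\end{equation}
The bound for the first summand follows by integrating the identity
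\[
(\partial_t - \Delta)(\rho |\bar A|^2)
= -2\rho |\uD \bar A|^2 + s\,(2 \bar A \bullet A_0 - |\bar A|^2) \,.
\]
For the second, note that $\rho \bar A \nabla\ell = \dive\sigma - \rho \dive \bar A$,
$|\dive\sigma| \le k + \sqrt t\, |\nabla k|$, and $\rho \ge \sqrt t\, k$. The Cauchy--Schwarz
inequality gives $|\nabla k|^2/k \le (|\nabla G_t|^2/G_t) * \|\lambda\|$. Therefore
\[
\int |\dive \sigma|^2/\rho \le 2 t^{-1/2} \int \bigl( k + t |\nabla k|^2/k \bigr)
\le C t^{-1/2} \mass(\lambda) \,,
\]
and~\eqref{eq:dissipation} follows.

\emph{Step 2. We single out the direction in which $\bar A$ may degenerate.} By~\eqref{eq:rank} and
compactness, the second smallest singular value of the elements of $\mathcal{K}$ is at least some
$3c_0 > 0$. Where the smallest singular value $s_1$ of $\bar A$ is less than $3c_0$, the number
$s_1^2$ is a simple eigenvalue of $\bar A^* \bar A$. There $s_1^2$ and the unit eigenvector $\pm v$
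are locally smooth functions of~$\bar A$. Let $\chi \in [0,1]$ be a smooth function of $s_1^2$ which
equals $1$ for $s_1 \le c_0$ and $0$ for $s_1 \ge 2c_0$, and put $w = \pm\chi v$. Only expressions
which are even in $w$ will occur, and these are globally defined. For $p \in \R^{n+1}$ the component
of $p$ orthogonal to $v$ is bounded by $C|\bar A p|$, and so is all of $p$ wherever $s_1 \ge c_0$.
Since $\partial_i v \perp v$, we obtain
\begin{equation}
\label{eq:w}
0 \le |p|^2 - (p \bullet w)^2 \le C |\bar A p|^2 \,, \quad
|p \bullet \partial_i w| \le C |\uD \bar A|\, |\bar A p| \,, \quad
|\uD w| \le C |\uD \bar A| \,.
\end{equation}
The field $Y = w \dive w - (\uD w) w$ satisfies
$|\dive Y| = |(\dive w)^2 - \trace (\uD w)^2| \le C |\uD \bar A|^2$.

\emph{Step 3. We estimate an entropy.} Fix a smooth convex $\beta : \R \to \R$ with $\beta = 0$ on
$(-\infty,0]$, $\beta' = 1$ on $[1,\infty)$, and $\beta'' \le 2$. Define
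\[
\mathcal{E}(t) = \int \rho\, \beta(\ell) \,, \qquad \Psi = \rho\, \beta'(\ell) \,, \qquad
\Xi = \int_0^\rho \beta'\bigl( \log (\sqrt t\, y R^n/N) \bigr) \ud y \,.
\]
Then $0 \le \Psi \le \rho$, $0 \le \Xi \le \rho$, $\nabla\Xi = \Psi \nabla\ell$, and
$\nabla\Psi = \rho\,(\beta' + \beta'')(\ell) \nabla\ell$. As $s \ge 0$,
\[
\mathcal{E}'(t) = \int (\beta + \beta')(\ell)\, (\Delta\rho + s) + \frac{1}{2t} \int \Psi
\ge \frac{1}{2t} \int \Psi - \int \nabla\Psi \bullet \nabla\ell \,.
\]
Using~\eqref{eq:w} and integrating by parts twice, we get
\begin{align*}
\int \nabla\Psi \bullet \nabla\ell
&\le \int (w \bullet \nabla\Psi)(w \bullet \nabla\ell) + C\,\mathcal{I}(t) \\
&= -\int \Psi\, \uD^2\ell(w,w) + \int \Xi \dive Y - 2 \int \Psi\, \nabla\ell \bullet (\uD w) w
+ C\,\mathcal{I}(t) \\
&\le \frac{1}{2t} \int \Psi + C\,\mathcal{I}(t) \,.
\end{align*}
Thus $\mathcal{E}' \ge -C\,\mathcal{I}$. At $t = R^2$ we have $\ell \le 0$, so $\mathcal{E}(R^2) = 0$.
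By~\eqref{eq:dissipation}, $\mathcal{E}(t) \le CN$ for all $t \le R^2$.

\emph{Step 4.} If $|y - x| \le \sqrt t$, then
$\sqrt t\, \rho(y) \ge c\, t^{-n/2} \HM^n(S \cap \cball{x}{\sqrt t})$. Moreover
\[
\mathcal{E}(t) \ge \int_S \int_{\cball{x}{\sqrt t}} G_t(y-x)\, \beta(\ell(y)) \ud y \ud \HM^n(x) \,.
\]
The set $S$ has density one at almost all of its points, so Fatou's lemma yields, as $t \to 0^+$,
\[
\HM^n(S)\, \beta\bigl( \log (c R^n/N) \bigr) \le CN \,.
\]
Now take $R = \Gamma\, \mass(m)^{1/n}$. If $R\,\mass(\lambda) \ge \mass(m)$, the conclusion is
trivial. Otherwise $N \le 2\mass(m)$ and
$\HM^n(S)\, \beta(\log(c\Gamma^n/2)) \le 2C\,\mass(m)$, which gives the conclusion for
large~$\Gamma$.
\end{proof}

\begin{remark}
Lemma~\ref{lem:isoperimetric} is a variant of the anisotropic Michael--Simon inequality. For
rectifiable varifolds that inequality is due to Firester and Tsiamis~\cite{FT26} and to De~Philippis,
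Gennaioli, Pigati, and Rindler~\cite{DGPR26}, after De~Philippis and Pigati~\cite{DP26}. For diffuse
surfaces in the Euclidean case see~\cite{MS18}. We claim no originality for the inequality or for the
use of the heat flow. A proof is included because our measures $m$ have an absolutely continuous
part.
\end{remark}

\section{Controlling mass with the potential}

In this section we assume~\ref{mr:setup}.

\begin{lemma}
\label{lem:pressure}
For every $\varepsilon > 0$ there is $\Gamma < \infty$, depending only on $\varepsilon$, $n$, and
$\phi$, such that if $b \in \R$, $\zeta \in \cnt{1}_c(\Omega)$, $0 \le \zeta \le 1$, and
$\mathsf{m} = \int \zeta \ud \mu + \int \zeta |u - b|$, then
\[
\mu\{ \zeta > \tfrac12 \} \le \varepsilon\, \mathsf{m} + \Gamma\, \mathsf{m}^{1/n}
\Bigl( \int |B_\phi(\nu) \nabla\zeta| \ud V + |b| \int \zeta \ud \mu
+ \int |u-b|\, |\nabla\zeta| + \int \zeta \ud \gamma \Bigr) \,.
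\]
\end{lemma}

\begin{proof}
Define
\[
q_j = (u_j - b)^+ - (u_j - b) \chi_{E_j} \,, \qquad
\sigma_j = B_\phi(\nu_{E_j})\, \mu_j + q_j \mathbf{1}\, \LM^{n+1} \,,
\]
and observe that $0 \le q_j \le |u_j - b|$. From~\ref{def:pair}\ref{pair:b} we obtain
\[
\int \uD g \bullet \mathrm{d}\sigma_j
= b \int g \bullet \nu_{E_j} \ud \mu_j
+ \int \bigl( \chi_{E_j} - \chi_{\{u_j > b\}} \bigr) \nabla u_j \bullet g
\quad \text{for $g \in \cnt{1}_c(\Omega,\R^{n+1})$} \,.
\]
Hence $\|\dive \sigma_j\| \le |b| \mu_j + |\nabla u_j| \LM^{n+1}$. By~\ref{mr:K} we can write
$\sigma_j = A_j m_j$, where $A_j$ takes values in $\mathcal{K}$ and
$m_j = \phi(\nu_{E_j}) \mu_j + \frac{n+1}{n} q_j \LM^{n+1}$. We apply~\ref{lem:isoperimetric}, with a
small multiple of $\varepsilon$, to
\[
m = 2\, (\inf \phi[\sphere])^{-1} \zeta\, m_j \quad \text{and} \quad
S = \rb E_j \cap \{ \zeta > \tfrac12 \} \,,
\]
noting that $\dive(\zeta\sigma_j) = \sigma_j \nabla\zeta + \zeta \dive\sigma_j$. Then we let
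$j \to \infty$.
\end{proof}

\begin{lemma}
\label{lem:iteration}
There is $\varepsilon_0 > 0$, depending only on $n$ and $\phi$, with the following property. Suppose
\begin{gather*}
r > 0 \,, \quad b \in \R \,, \quad |b| r \le 1 \,, \quad f \in \cnt{1}_c(\Omega) \,, \quad
0 \le f \le 1 \,, \quad \mu\{ f > 0 \} \le \varepsilon_0 r^n \,, \\
0 \le \psi \in L^2(V) \,, \qquad
|B_\phi(\nu) \nabla f(x)| \le r^{-1} + \psi(x,\nu) \text{ for $V$ almost all $(x,\nu)$} \,.
\end{gather*}
Then
\[
\mu\{ f = 1 \} \le \int (f + r|\nabla f|)\, |u - b| + r \int f \ud \gamma
+ C\, \mu\{ f > 0 \}^{2/n} \int \psi^2 \ud V \,.
\]
\end{lemma}

\begin{proof}
Denote by $D$ the sum of the first two terms on the right, and set $J = \int \psi^2 \ud V$ and
$m_\infty = \mu\{f = 1\}$. We may assume $m_\infty > D$. For $k \ge 0$ let
$m_k = \mu\{ f > 1 - 2^{-k} \}$. For $k \ge 1$ let $\zeta_k = \eta_k \circ f$, where
$\eta_k \in [0,1]$ is smooth, vanishes below $1 - 2^{-k}$, equals $1$ above $1 - 2^{-k-1}$, and
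$|\eta_k'| \le 2^{k+2}$. Note that $\zeta_k \le 2f$ and $D < m_\infty \le m_k$.

We apply~\ref{lem:pressure} to $\zeta_k$ with $3\varepsilon = 2^{-n-1}$. We have
$\mathsf{m} \le 3 m_k$, and the sum in parentheses is at most
\[
C\, 2^k \bigl( m_k/r + (J m_k)^{1/2} \bigr) \le C\, 2^k m_k \Lambda \,, \quad \text{where }
\Lambda = r^{-1} + (J/m_\infty)^{1/2} \,.
\]
Therefore, for some $C_1$ depending only on $n$ and $\phi$,
\[
m_{k+1} \le m_k \bigl( 2^{-n-1} + C_1 2^k m_k^{1/n} \Lambda \bigr) \quad \text{for $k \ge 1$} \,.
\]
If $2 C_1 m_0^{1/n} \Lambda \le 2^{-n-1}$, induction gives $m_{k+1} \le 2^{-n} m_k$ for all
$k \ge 1$, and so $m_\infty = 0$, which is false. Hence $m_0^{1/n} \Lambda \ge c_1 := 2^{-n-2}/C_1$.
With $\varepsilon_0 = (c_1/2)^n$ we conclude that $m_0^{1/n} (J/m_\infty)^{1/2} \ge c_1/2$.
\end{proof}

\begin{corollary}
\label{cor:far}
If $a$ is good for $M$ and $\delta > 0$, then
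\[
\mu\bigl( \cball ar \cap \{ x : |(x-a) \bullet \nu_M(a)| \ge \delta r \} \bigr) = o(r^{n+1})
\quad \text{as $r \to 0^+$} \,.
\]
\end{corollary}

\begin{proof}
Choose a smooth $f_1 \in [0,1]$, with compact support in $\oball 02 \without \nu_M(a)^\perp$, which
equals $1$ on $\cball 01 \cap \{ x : |x \bullet \nu_M(a)| \ge \delta \}$. Let
$f(x) = f_1((x-a)/r)$. For small $r$ the support of $f$ does not meet $M$, so
$\mu\{f > 0\} = o(r^n)$. Lemma~\ref{lem:iteration}, with $b = u(a)$, $\psi = 0$, and a fixed small
multiple of $r$ in place of $r$, bounds $\mu\{f = 1\}$ by a fixed multiple of $\mathcal{D}(2r)$.
\end{proof}

\begin{remark}
The idea of obtaining such superlinear decay from an isoperimetric inequality is taken
from~\cite{Men09}. The iteration in~\ref{lem:iteration} is that of De~Giorgi.
\end{remark}

\section{The uppermost sheet}

\begin{miniremark}
\label{mr:operator}
In this section $U = \oball 01 \subseteq \R^n$ and
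$\cyl = \cball 02 \times [-1,1] \subseteq \R^n \times \R$. Let $\flux$ be the gradient of the convex
function $p \mapsto \phi(-p,1)$ on $\R^n$. It is bounded, monotone, and of class $\cnt{1}$. At a point
where a function $v$ is twice differentiable we write
\[
Lv = \uD\flux(\nabla v) \bullet \uD^2 v \,.
\]
If $v$ is of class $\cnt{2}$, then $Lv = \dive \flux(\nabla v) = -H_\phi[d]$ for
$d(x,z) = z - v(x)$. If $\phi$ is straight, then $\flux(0) = 0$ and $\uD\flux(0) = \mathbf{1}$.
\end{miniremark}

\begin{lemma}
\label{lem:sheet}
Suppose $(E,u)$ is a Gibbs--Thomson pair in a neighbourhood of $\cyl$,
\begin{gather*}
0 < 2t \le \delta \le 1 \,, \quad b \in \R \,, \quad \varepsilon > 0 \,, \quad
S = \cball 02 \cap \{ x : (x,t) \in \partial E \} \,, \quad \HM^{n-1}(S) < \infty \,, \\
K = \bigl( \Clos E \cap (\cball 02 \times [-\delta,t]) \bigr) \cup
\bigl( \cball 02 \times \{-\delta\} \bigr) \,, \quad
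f(x) = \max\{ z : (x,z) \in K \} \text{ for $x \in U$} \,.
\end{gather*}
Then there exist a Lipschitzian $v : \Clos U \to [-\delta,\delta]$ and $0 \le \psi \in L^1(U)$ such
that
\begin{gather*}
\LM^n\{ |v - f| > \varepsilon \} \le \varepsilon \,, \qquad
\dive \flux(\nabla v) \ge -b - \psi \text{ in the sense of distributions in $U$} \,, \\
\int_U \psi \le \varepsilon + \int_{\cyl} \bigl( |u - b| + |\nabla u| \bigr)
+ |b|\, \LM^n\{ f = -\delta \text{ or } f = t \} + C\, \HM^{n-1}(S) \,.
\end{gather*}
\end{lemma}

\begin{proof}
Given $\varepsilon' > 0$, cover the compact set $S$ by finitely many balls $\oball{x_i}{\rho_i}$ with
$\sum_i \rho_i^{n-1} \le C \HM^{n-1}(S) + \varepsilon'$ and $\sum_i \rho_i^n \le \varepsilon'$. Define
\[
k_i(x) = \delta - \tfrac12 \delta\, |x - x_i|^2/\rho_i^2 \,, \qquad B_i = \cball{x_i}{2\rho_i} \,.
\]
Then $k_i > t$ on $\oball{x_i}{\rho_i}$ and $k_i < -\delta$ outside $B_i$. Since $L k_i \le 0$ and
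$\flux$ is bounded, the divergence theorem gives $\int_{B_i} |L k_i| \le C \rho_i^{n-1}$. For $s > 0$
and $x \in \Clos U$ put
\[
f_s(x) = \max\{ z - |x-y|^2/s : (y,z) \in K \} \,, \qquad v = \max\{ f_s, k_1, k_2, \ldots \} \,.
\]
The function $v$ is Lipschitzian and semiconvex, and $-\delta \le f \le f_s \le t$. Every maximiser
$(y,z)$ satisfies $|x-y|^2 \le 2s$. Since $f$ is upper semicontinuous, $f_s \downarrow f$ as
$s \downarrow 0$. We take $s$ so small that $\sqrt{2s}$ is less than $1$ and less than the distance
from $S$ to the complement of $\bigcup_i \oball{x_i}{\rho_i}$.

By Alexandrov's theorem $v$ is twice differentiable at almost every $x \in U$. Fix such an $x$. If
$v(x) = k_i(x)$ for some $i$, then $x \in B_i$ and $Lv(x) \ge Lk_i(x)$. Otherwise $v = f_s$ near $x$
and $x \notin \bigcup_i \oball{x_i}{\rho_i}$. Let $(y,z)$ be a maximiser for $x$; then $|y| < 2$ and
$y \notin S$. There are two cases.

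Suppose $z = -\delta$ or $z = t$. Then $K$ contains a horizontal disc centred at $(y,z)$; for $z = t$
this is because $(y,t) \in \Clos E \without \partial E$. Maximality forces $y = x$. Hence
$f(x) = v(x) = z$ and $v \ge z$ near $x$, so $Lv(x) \ge 0$.

Suppose $-\delta < z < t$. Let $P$ be the second order Taylor polynomial of $v$ at $x$ plus a positive
multiple of $|\cdot - x|^2$, so that $P \ge f_s$ near $x$. For $(y',z') \in \Clos E$ near $(y,z)$,
\[
z' - |x-y|^2/s \le f_s(y' + x - y) \le P(y' + x - y) \,,
\]
with equality at $(y,z)$. Thus $(y,z) \in \partial E$, and~\ref{def:pair}\ref{pair:c} gives
$LP(x) \ge -u(y,z)$. Letting the multiple tend to zero, we get $Lv(x) \ge -u(y,z)$.

Let $\omega$ be a modulus of continuity of $u$ on $\cyl$. We have shown that $Lv \ge -b - \psi$ almost
everywhere in $U$, where
\[
\psi = \sup_{|z| \le 1} |u(\cdot,z) - b| + \omega(\sqrt{2s})
+ |b|\, \chi_{\{ f = -\delta \text{ or } f = t \}} + \sum_i (|b| + |Lk_i|)\, \chi_{B_i} \,.
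\]
For the mollifications $v'$ of $v$ the functions $Lv' = \dive \flux(\nabla v')$ are uniformly bounded
below and converge to $Lv$ almost everywhere. By Fatou's lemma the inequality therefore holds in the
sense of distributions. Finally,
$\sup_{|z| \le 1} |u(x,z) - b| \le \int_{-1}^1 (|u-b| + |\nabla u|)(x,z) \ud z$ for almost all $x$, and
$v = f_s$ outside $\bigcup_i B_i$. It remains to choose first $\varepsilon'$ and then $s$ small.
\end{proof}

\begin{lemma}
\label{lem:replacement}
Suppose $\phi$ is straight. There is $0 < \delta \le 1/4$, depending only on $n$ and $\phi$, with the
following property. If $-\delta \le b < b' \le \delta$, $v : \Clos U \to [-\delta,\delta]$ is
Lipschitzian, $0 \le \psi \in L^1(U)$, and $\dive \flux(\nabla v) \ge -b - \psi$ in the sense of
distributions, then there exists $g \in W^{2,n+1}(U)$ such that
\[
\|g\|_{W^{2,n+1}} \le C \,, \qquad Lg \ge -b' \text{ almost everywhere} \,, \qquad
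\LM^n\{ g \ne v \} \le \frac{\unitvol}{4} + \frac{1}{b' - b} \int_U \psi \,.
\]
\end{lemma}

\begin{proof}
Let $p = n+1$. The Laplacian is an isomorphism of $W^{2,p} \cap W^{1,p}_0(U)$ onto $L^p(U)$;
cf.~\cite[9.15, 9.17]{GT}. By the Neumann series there is $0 < \kappa_0 \le 1/2$ such that the same
holds, with uniform bounds, for $w \mapsto A \bullet \uD^2 w$ whenever
$\sup |A - \mathbf{1}| \le \kappa_0$. Because $\phi$ is straight, there is $\kappa > 0$ such that
$|\uD\flux - \mathbf{1}| \le \kappa_0$ on $\cball{0}{\kappa}$.

For a positive integer $k$ let $\omega_k : \R \to [-b',\sqrt\delta]$ be continuous, equal to $-b'$
below $-1/k$, and equal to $\sqrt\delta$ above $1/k$. Given $w \in \cnt{1}(\Clos U)$ with
$|\nabla w| \le \kappa$ and $w = 2\delta$ on $\partial U$, solve
\[
\uD\flux(\nabla w) \bullet \uD^2 g = \omega_k(w - v) \text{ in $U$} \,, \qquad
g = 2\delta \text{ on $\partial U$} \,.
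\]
Then $\|g - 2\delta\|_{W^{2,p}} + \|g - 2\delta\|_{\cnt{1}} \le C\sqrt\delta$, which is at most
$\kappa$ if $\delta$ is small. The map $w \mapsto g$ is continuous and compact, so by Schauder's
theorem it has a fixed point $g_k$. A subsequence of $g_k$ converges in $\cnt{1}$ and weakly in
$W^{2,p}$. Its limit $g$ obeys the same bounds, and $Lg = \dive \flux(\nabla g)$ satisfies, almost
everywhere,
\[
-b' \le Lg \le \sqrt\delta \,, \qquad Lg = -b' \text{ on $\{g < v\}$} \,, \qquad
Lg = \sqrt\delta \text{ on $\{g > v\}$} \,.
\]

For $s > 0$ the Lipschitzian function $\vartheta = \min\{ (v-g)^+/s, 1 \}$ has compact support in $U$.
By monotonicity of $\flux$,
\[
0 \le \int \bigl( \flux(\nabla v) - \flux(\nabla g) \bigr) \bullet \nabla\vartheta
\le \int (b + \psi - b')\, \vartheta \,.
\]
Letting $s \to 0^+$ we obtain $(b' - b)\, \LM^n\{ g < v \} \le \int_U \psi$.

Where $Lg > \delta$ we have $g \ge v \ge -\delta$, and so $(2\delta - g) Lg \le 3\delta^{3/2}$.
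Elsewhere $|Lg| \le \delta$ and $|2\delta - g| \le C\sqrt\delta$. Consequently
\[
\frac12 \int_U |\nabla g|^2 \le \int_U \flux(\nabla g) \bullet \nabla g
= \int_U (2\delta - g)\, Lg \le C \delta^{3/2} \,.
\]
Fix $\zeta \in \cnt{\infty}_c(U)$ with $0 \le \zeta \le 1$ and
$\LM^n(U \cap \{\zeta \ne 1\}) \le \unitvol/8$. Since $Lg + \delta \ge 0$,
\[
\sqrt\delta \int_{\{g > v\}} \zeta \le \int_U \zeta\, (Lg + \delta)
= -\int_U \flux(\nabla g) \bullet \nabla\zeta + \delta \int_U \zeta \le C \delta^{3/4} \,.
\]
Hence $\LM^n\{ g > v \} \le \unitvol/8 + C\delta^{1/4} \le \unitvol/4$ if $\delta$ is small.
\end{proof}

\begin{remark}
Upper and lower envelopes were used for this problem by Sch\"atzle~\cite{Sch01}, and $f_s$ is the
usual sup-convolution of viscosity theory. The test function $\vartheta$ is the one from Kato's
inequality and the $L^1$ theory of Brezis and Strauss~\cite{BS73}. Penalising the $L^1$ distance to a
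given object in order to bound its curvature goes back to~\cite{BGT87}. What matters here is that the
penalty is asymmetric. The bound $Lg \ge -b'$ is built into the equation, and $\psi$ affects only the
size of $\{ g \ne v \}$.
\end{remark}

\begin{theorem}
\label{thm:density}
Suppose~\ref{mr:setup} holds, $a$ is good for $M$, $u(a) < q < \infty$, and
\[
R_q = R(E) \cap \{ x : H_\phi(E,x) \le q \} \,.
\]
Then $\liminf_{r \to 0^+} r^{-n} \HM^n(R_q \cap \cball ar) > 0$.
\end{theorem}

\begin{proof}
By~\ref{mr:linear}, \ref{mr:straight}, and~\ref{rem:good} we may assume that $a = 0$,
$\nu_M(0) = e$, and $\phi$ is straight. Let $\delta$ be as in~\ref{lem:replacement}. For small $r > 0$
set $b = r u(0)$ and $b' = rq$, so that $-\delta \le b < b' \le \delta$. We rescale all objects by $r$
as in~\ref{rem:pair}, keeping their names. The symbols $o(1)$ and $o(r)$ refer to $r \to 0^+$, and the
limit $j \to \infty$ is always taken first.

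For small $r$ the set $M \cap \cyl$ is the graph of a $\cnt{1}$ function $f_0$ with
$|f_0| \le \delta/8$, on which $\nu_M$ is the upward normal. From~\ref{def:good} and~\ref{cor:far} we
have
\begin{gather}
\label{eq:small}
\limsup_{j \to \infty} \int_{\cyl} \bigl( |u_j - b| + |\nabla u_j| \bigr) = o(r) \,, \qquad
\mu(\cyl \cap \{ z \ge \delta/4 \}) = o(r) \,, \\
\notag
\omega := \mu(\cyl \without M) + 16\delta^{-1} \LM^{n+1}\bigl( \cyl \cap (E \symdiff \{z < 0\}) \bigr)
= o(1) \,.
\end{gather}
By Eilenberg's inequality~\cite[2.10.25]{Fed69} and~\ref{def:pair}\ref{pair:a} there are
$t_j \in [\delta/4,\delta/2]$ such that
\begin{equation}
\label{eq:slice}
\HM^{n-1}(\cyl \cap \partial E_j \cap \{ z = t_j \})
\le C \delta^{-1} \mu_j(\cyl \cap \{ z \ge \delta/4 \}) \,.
\end{equation}
Let $f_j$, $v_j$, and $\psi_j$ be given by~\ref{lem:sheet} applied to $(E_j,u_j)$ with $t = t_j$ and
$\varepsilon = 1/j$. We claim that
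\begin{equation}
\label{eq:close}
\limsup_{j \to \infty} \LM^n\{ |f_j - f_0| > s \} \le \omega \quad \text{for $0 < s < \delta/16$} \,.
\end{equation}
For $x \in U$ consider the segments $I^+ = \{x\} \times [f_0(x) + s, t_j]$ and
$I^- = \{x\} \times [-\delta, f_0(x) - s]$. The set of $x$ for which one of them meets $\partial E_j$
has measure at most $\mu_j(\cyl \cap \{ |z - f_0| \ge s \})$, and the upper limit of these numbers is
at most $\mu(\cyl \without M)$. For the remaining $x$, the inequality $f_j(x) > f_0(x) + s$ implies
$I^+ \subseteq E_j$, while $f_j(x) < f_0(x) - s$ implies $I^- \cap E_j = \varnothing$. In either case
$\cyl \cap (E_j \symdiff \{z < 0\})$ contains a vertical segment of length $\delta/16$ over $x$. This
proves~\eqref{eq:close}.

In particular $\limsup_j \LM^n\{ f_j = -\delta \text{ or } f_j = t_j \} \le \omega$. Together
with~\eqref{eq:small} and~\eqref{eq:slice} this gives
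\[
\limsup_{j \to \infty} \int_U \psi_j = o(r) = o(1)\,(b' - b) \,.
\]
Let $g_j$ be obtained from $v_j$ by~\ref{lem:replacement}. A subsequence converges in
$\cnt{1}(\Clos U)$ to some $g \in W^{2,n+1}(U)$, and $Lg \ge -b'$ almost everywhere. For fixed $s$ and
large $j$ in this subsequence,
\[
\{ |g - f_0| > 3s \} \subseteq \{ g_j \ne v_j \} \cup \{ |v_j - f_j| > s \} \cup \{ |f_j - f_0| > s \} \,.
\]
Letting $j \to \infty$ and then $s \to 0^+$, we find $\LM^n\{ g \ne f_0 \} \le \unitvol/4 + o(1)$.
Since $\HM^n(\cyl \cap M \without M_E) = o(1)$, the set
\[
Z = M_E \cap \{ (x,g(x)) : x \in U ,\, g(x) = f_0(x) \}
\]
satisfies $\HM^n(Z) \ge \unitvol/2$ for all small $r$.

Outside a set of arbitrarily small measure, $g$ and its first two derivatives agree with those of a
$\cnt{2}$ function; cf.~\cite[3.10.5]{Zie89}. Moreover $\nu_E$ points upwards on $Z$. Hence almost all
points $(x,g(x))$ of $Z$ lie in $R(E)$ and satisfy $H_\phi(E,(x,g(x))) = -Lg(x) \le rq$. Undoing the
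rescaling, we obtain $\HM^n(R_q \cap \cball{0}{3r}) \ge \unitvol\, r^n/2$ for all small $r$.
\end{proof}

\section{Locality of the mean curvature}

\begin{miniremark}
\label{mr:along}
In this section we assume that~\ref{mr:setup} holds, $M$ is of class $\cnt{2}$, and $a$ is good
for~$M$. Choose orthonormal coordinates with $a = 0$ and $\nu_M(0) = e$. Near $0$ we have
$M = \{ d = 0 \}$, where $d(x,z) = z - f_0(x)$ and $f_0$ is of class $\cnt{2}$. Define
\begin{gather*}
b = u(0) \,, \quad \xi = \nabla\phi \circ \nabla d \,, \quad
\tau(x,\nu) = \tau\bigl( \nu, \nabla d(x)/|\nabla d(x)| \bigr) \,, \\
Y(r) = \int_{(\cball 0r \without M) \times \sphere} \tau \ud V \,, \qquad
\Phi(r) = \frac{Y(r) + \mathcal{D}(r)}{r} + \mu(\cball 0r \without M) \,.
\end{gather*}
At each point the $\cnt{1}$ field $\xi$ spans the image of the normal line under the straightening map
of the level set of $d$. Radii are assumed to be small, and constants may now also depend on $b$ and
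$d$. Integrating along vertical lines, we see that for $\zeta \in \cnt{1}_c(\oball 0r)$ with
$0 \le \zeta \le 1$ and $|\nabla\zeta| \le C/r$, and for $0 \le k \in L^1(\R)$,
\begin{equation}
\label{eq:trace}
\int \zeta\, |u - b|\, (k \circ d) \le \|k\|_{L^1} \int |\nabla(\zeta (u-b))|
\le C \|k\|_{L^1} \mathcal{D}(r)/r \,.
\end{equation}
\end{miniremark}

\begin{lemma}[Caccioppoli-type inequality]
\label{lem:caccioppoli}
For $s > 0$ there holds
\[
\int_{(\cball{0}{r/2} \cap \{ |d| \le s \}) \times \sphere} \tau^2 \ud V \le C s\, \Phi(r) \,.
\]
In particular, $\tau(x,\nu) = 0$ for $V$ almost all $(x,\nu)$ with $x \in M$ near $0$.
\end{lemma}

\begin{proof}
Let $\zeta$ be as in~\eqref{eq:trace} with $\zeta = 1$ on $\cball{0}{r/2}$. Let $\eta$ be smooth, odd,
and nondecreasing, with $|\eta| \le 2$ and $\eta' \ge 1/s$ on $[-s,s]$. For
$g = \zeta\, \eta(d)\, \xi$ we get from~\eqref{eq:tilt-upper} and~\eqref{eq:tilt-lower}
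\begin{align*}
B_\phi(\nu) \bullet \uD g
&= \zeta \eta'(d)\, \xi \bullet B_\phi(\nu) \nabla d
+ \eta(d) \bigl( \nabla\zeta \bullet B_\phi(\nu)^* \xi + \zeta\, B_\phi(\nu) \bullet \uD\xi \bigr) \\
&\ge c\, \zeta \eta'(d)\, \tau^2 - C (\tau/r + 1)\, \chi_{\cball 0r \without M} \,.
\end{align*}
On the other hand, since $g = 0$ on $M$, inequality~\eqref{eq:trace} with $k = \eta'$ gives
\[
\int_E \dive(ug) = b \int_{\rb E} g \bullet \nu_E \ud \HM^n
+ \int_E \bigl( \nabla u \bullet g + (u-b) \dive g \bigr)
\le C \mu(\cball 0r \without M) + C\, \mathcal{D}(r)/r \,.
\]
The inequality now follows from~\eqref{eq:limit}, and the postscript by letting $s \to 0^+$.
\end{proof}

\begin{lemma}
\label{lem:tilt}
$Y(r) = o(r^{n+1})$ as $r \to 0^+$.
\end{lemma}

\begin{proof}
Fix a small $r$ and abbreviate $\Phi = \Phi(r)$, $\mathcal{D} = \mathcal{D}(r)$,
\[
\alpha = r^{-n} \mu(\cball 0r \without M) \,, \qquad
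m(\varrho,s) = \mu(\cball{0}{\varrho} \cap \{ |d| \ge s \}) \,.
\]
We may assume $\Phi > 0$. Let $0 < s \le r$ and $\varrho \in \{ r/2, r/4 \}$. Put
$f = \zeta\, \eta_1(|d|/s)$, where $\zeta$ is a standard cutoff function for $\cball{0}{\varrho/2}$ in
$\oball{0}{\varrho}$, and $\eta_1 \in [0,1]$ is a fixed smooth function equal to $0$ on $[0,1/2]$ and
to $1$ on $[1,\infty)$. By~\eqref{eq:tilt-upper},
\[
|B_\phi(\nu) \nabla f| \le C/r + \psi \,, \quad \text{where }
\psi = C s^{-1} \tau\, \chi_{\cball{0}{r/2} \cap \{ |d| \le s \}} \,,
\]
and $\int \psi^2 \ud V \le C\Phi/s$ by~\ref{lem:caccioppoli}. Since $\alpha = o(1)$, we may
apply~\ref{lem:iteration} with $r/C$ in place of $r$. Using~\eqref{eq:trace}, we obtain
\[
m(\varrho/2,s) \le C\,\mathcal{D} + C\, m(\varrho,s/2)^{2/n}\, \Phi/s \,.
\]
Write $\lambda = s r^{n-2}/\Phi$ and note that $\mathcal{D} \le r^2\Phi/s = r^n/\lambda$. The choice
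$\varrho = r/2$ gives $m(r/4,s) \le C r^n/\lambda$ for all $s \le r$. The choice $\varrho = r/4$ then
gives $m(r/8,s) \le C\,\mathcal{D} + C \lambda^{-2/n} r^2 \Phi/s$. Trivially also
$m(r/8,s) \le \alpha r^n = \alpha\lambda\, r^2 \Phi/s$. By H\"older's inequality
and~\ref{lem:caccioppoli},
\begin{align*}
\int_{(\cball{0}{r/8} \cap \{ s \le |d| < 2s \}) \times \sphere} \tau \ud V
&\le C \bigl( s\,\Phi\, m(r/8,s) \bigr)^{1/2} \\
&\le C (s\,\Phi\,\mathcal{D})^{1/2} + C r \Phi \min\{ (\alpha\lambda)^{1/2}, \lambda^{-1/n} \} \,.
\end{align*}
Summation over $s = 2^{-k} r$, $k \ge 0$, yields
\[
Y(r/8) \le C (r\Phi\,\mathcal{D})^{1/2} + C \alpha^{1/(n+2)} r\Phi \,.
\]
By~\ref{def:good} we have $\alpha = o(1)$, $\mathcal{D} = o(r^{n+1})$, and
$r\Phi = Y(r) + o(r^{n+1})$. Hence, for small $r$, the function $y(r) = r^{-n-1} Y(r)$ satisfies
$y(r/8) \le y(r)/2 + o(1)$. As $y$ is bounded on compact intervals of small positive radii,
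$y(r) \to 0$.
\end{proof}

\begin{theorem}
\label{thm:locality}
Suppose~\ref{mr:along} holds and $\theta = \density^n(\mu,a)$ exists and is finite. Then
\[
\theta\, H_\phi[d](a) = u(a) \,.
\]
\end{theorem}

\begin{proof}
Let $\zeta \ge 0$ be a smooth radial function supported in $\oball 01$ with
$\int_{e^\perp} \zeta \ud \HM^n = 1$. Put $\zeta_r(x) = \zeta(x/r)$ and $g_r = \zeta_r\, \xi$. Then
\[
B_\phi(\nu) \bullet \uD g_r
= \nabla\zeta_r \bullet B_\phi(\nu)^* \xi + \zeta_r\, B_\phi(\nu) \bullet \uD\xi \,.
\]
By~\eqref{eq:tilt-upper}, \ref{lem:caccioppoli}, and~\ref{lem:tilt}, the $V$~integral of the first
summand is bounded by $C Y(r)/r = o(r^n)$. In the second summand the complement of $M$ contributes
$o(r^n)$. On $M$ we have $\nu = \pm\nabla d/|\nabla d|$ for $V$ almost all $(x,\nu)$. There
$(\uD\xi)^* \nu = 0$, because $\uD^2\phi(\nabla d) \nabla d = 0$, and so
$B_\phi(\nu) \bullet \uD\xi = \phi(\nu) H_\phi[d]$. Consequently
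\[
\lim_{r \to 0^+} r^{-n} \int B_\phi(\nu) \bullet \uD g_r \ud V = \theta\, \phi(e)\, H_\phi[d](0) \,.
\]
On the other hand, $|g_r| + r\,|\uD g_r| \le C$, so~\ref{def:good} gives
\[
r^{-n} \int_E \dive(u g_r) = b\, r^{-n} \int_{\{z < 0\}} \dive g_r + o(1)
= b\, \xi(0) \bullet e + o(1) = b\, \phi(e) + o(1) \,.
\]
The two limits agree by~\eqref{eq:limit}.
\end{proof}

\begin{remark}
The proof of~\ref{thm:locality} follows that of~\cite[5.6]{KS}, which adapts~\cite{AM03}, and
\ref{lem:caccioppoli} is a truncated version of~\cite[3.4]{KS}. The straightened direction is
essential in both. With the Euclidean normal in place of $\xi$, the leading term
in~\ref{lem:caccioppoli} would in general be linear in the tilt and have no sign. The quadratic tilt
decay used in~\cite{KS} is replaced by~\ref{lem:tilt}, whose proof employs the truncation method of
Boccardo and Gallou\"et~\cite{BG89}.
\end{remark}

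\section{Proof of the main theorems}

\begin{proof}[Proof of~\ref{main:limit}]
Pass to a subsequence as in~\ref{mr:setup}; for~\ref{main:c} we extract it from the given one. Let $q$
be rational. By~\ref{rem:good} and~\ref{thm:density}, the set $R_q$ has positive lower density at
almost every $a \in \rb E$ with $u(a) < q$. By~\eqref{eq:zero-density}, almost every such $a$ belongs
to $R_q$. Hence $R(E)$ is almost all of $\rb E$, which is~\ref{main:a}, and $H_\phi(E,\cdot) \le u$
almost everywhere. Applying this to the pairs $(\Omega \without \Clos E_j, -u_j)$ gives
$-H_\phi(E,\cdot) \le -u$, and~\ref{main:b} follows.

By~\ref{main:a}, almost all of $\rb E$ is covered by countably many sets $M_E$ with $M$ of class
$\cnt{2}$. Almost every $a \in M_E$ is good for $M$, and there $\density^n(\mu,a)$ exists and is finite,
as one sees by differentiating $\mu$ with respect to $\HM^n \restrict M$. By~\ref{thm:locality}
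and~\ref{main:b} we get $\density^n(\mu,a)\, u(a) = u(a)$ almost everywhere on $\rb E$. This
proves~\ref{main:c}.
\end{proof}

\begin{miniremark}
\label{mr:scheme}
We recall the scheme of~\cite{LS95}. Let $\Omega$ and $E_0$ be as in~\ref{main:flow} and
$X = W^{1,2}(\Omega)$; constants may now depend on $\Omega$ and $E_0$. The family $\mathscr{E}$ of sets
$F \subseteq \Omega$ with $\LM^{n+1}(F) = \LM^{n+1}(E_0)$ and $\Per_\phi(F) \le \Per_\phi(E_0)$ is
compact in $L^1$. For $f \in L^2(\Omega)$ of mean zero let $\mathcal{N}f \in X$ be the solution of mean
zero of the Neumann problem $-\Delta \mathcal{N}f = f$, and put
$\|f\|_* = \|\nabla \mathcal{N} f\|_{L^2}$. By the Sobolev inequality there is $\iota > 1$ such that
\begin{equation}
\label{eq:dual}
\|\chi_F - \chi_{F'}\|_*^2 \le C\, \LM^{n+1}(F \symdiff F')^\iota
\quad \text{whenever $F$ and $F'$ have equal volume} \,.
\end{equation}
Given $h > 0$, set $E^0 = E_0$ and let $E^k$ minimise
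\[
\Per_\phi(F) + (2h)^{-1} \|\chi_F - \chi_{E^{k-1}}\|_*^2
\]
among sets of volume $\LM^{n+1}(E_0)$. Define
$v^k = -h^{-1} \mathcal{N}(\chi_{E^k} - \chi_{E^{k-1}})$. Then $v^k \in \cnt{1}(\Omega)$, because its
Laplacian is bounded. Comparison with $E^{k-1}$ gives
\begin{equation}
\label{eq:energy}
\Per_\phi(E^k) + \frac h2 \int_\Omega |\nabla v^k|^2 \le \Per_\phi(E^{k-1}) \,;
\end{equation}
in particular $E^k \in \mathscr{E}$.
\end{miniremark}

\begin{lemma}
\label{lem:scheme}
There is $\lambda^k \in \R$ such that, with $u^k = v^k + \lambda^k$ and after modifying $E^k$ on a null
set, $(E^k,u^k)$ is a Gibbs--Thomson pair in $\Omega$. Moreover
$\|u^k\|_X \le C (1 + \|\nabla u^k\|_{L^2})$, with $C$ independent of $h$ and $k$.
\end{lemma}

\begin{proof}
Write $E = E^k$ and $v = v^k$. Expanding the square and using~\eqref{eq:dual}, we get
\begin{equation}
\label{eq:almost}
\Per_\phi(E) - \int_E v \le \Per_\phi(F) - \int_F v + C h^{-1} \LM^{n+1}(E \symdiff F)^\iota
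\end{equation}
for all $F$ with the same volume as $E$. Under a smooth deformation $F_t$ of $E$ with compact support
in $\Omega$ we have $\LM^{n+1}(E \symdiff F_t) = O(|t|)$, so the last term is $o(|t|)$. As $\Omega$ is
connected, some deformation changes the volume to first order. The Lagrange multiplier rule therefore
provides $\lambda = \lambda^k$ such that~\ref{def:pair}\ref{pair:b} holds with $u = v + \lambda$.

By compactness of $\mathscr{E}$ there are finitely many $g_i \in \cnt{\infty}_c(\Omega,\R^{n+1})$ such
that each $F \in \mathscr{E}$ satisfies $\int_F \dive g_i > 1$ for some $i$.
Testing~\ref{def:pair}\ref{pair:b} with the appropriate $g_i$ and using Poincar\'e's inequality, we get
$|\lambda| \le C(1 + \|\nabla v\|_{L^2})$. This proves the postscript.

Let $\mathcal{J}(F) = \Per_\phi(F) - \int_F u$ and $a \in \Omega$. Choose $\varrho > 0$ with
$\cball{a}{\varrho} \subseteq \Omega$ and $g \in \cnt{\infty}_c(\Omega \without \cball{a}{\varrho},\R^{n+1})$
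with $\int_E \dive g \ne 0$. Suppose $E \symdiff F \subseteq \cball{a}{\varrho/2}$ has small volume
$\epsilon$. We can restore the volume of $F$ by following the flow of $g$ for a time $O(\epsilon)$. This
changes $F$ by a set of volume $O(\epsilon)$ and, since $E$ is stationary for $\mathcal{J}$, it changes
$\mathcal{J}$ by $o(\epsilon)$. Thus~\eqref{eq:almost} gives, uniformly in $F$,
\begin{equation}
\label{eq:local}
\mathcal{J}(E) \le \mathcal{J}(F) + o\bigl( \LM^{n+1}(E \symdiff F) \bigr) \,.
\end{equation}
In particular $E$ locally minimises $\Per_\phi$ up to a multiple of the volume. The standard density
estimates for such sets (see e.g.~\cite[\S2]{DM15}) show that $E$ has an open representative
satisfying~\ref{def:pair}\ref{pair:a}.

Let $a$ and $d$ be as in~\ref{def:pair}\ref{pair:c} and suppose $H_\phi[d](a) > u(a)$. Subtracting
$|x-a|^4$ from $d$, we may assume $d(x) \le -|x-a|^4$ for $x \in E$ near $a$. For small $s > 0$ let
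$E_s$ be the part of $E \cap \{ d > -s \}$ near $a$. It has positive volume and is contained in
$\cball{a}{s^{1/4}}$. The field $\xi = \nabla\phi \circ \nabla d$ satisfies
$\xi \bullet \nu \le \phi(\nu)$ for all $\nu$, with equality for $\nu = \nabla d$. So for almost all
small $s$ the divergence theorem yields
\[
\mathcal{J}(E) - \mathcal{J}(E \without E_s) \ge \int_{E_s} (\dive\xi - u)
\ge \tfrac12 \bigl( H_\phi[d](a) - u(a) \bigr) \LM^{n+1}(E_s) \,,
\]
contrary to~\eqref{eq:local}. The same argument applies to the complement of $E$.
\end{proof}

\begin{proof}[Proof of~\ref{main:flow}]
For $(k-1)h < t \le kh$ put $E_h(t) = E^k$ and $u_h(t) = u^k$, and let $E_h(0) = E_0$.
By~\eqref{eq:energy},
\begin{equation}
\label{eq:energy-h}
\Per_\phi(E_h(t)) + \frac12 \int_0^t \!\! \int_\Omega |\nabla u_h|^2 \le \Per_\phi(E_0) \,.
\end{equation}
Since $\chi_{E^k} - \chi_{E^{k-1}} = h \Delta u^k$ with Neumann conditions, it follows that
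$\|\chi_{E_h(t)} - \chi_{E_h(s)}\|_* \le C(|t-s| + h)^{1/2}$. On the compact family $\mathscr{E}$ the
norm $\|\cdot\|_*$ induces the $L^1$ topology. By the Arzel\`a--Ascoli theorem and~\ref{lem:scheme}
there is a sequence $h_j \to 0$ along which, with $E_j = E_{h_j}$ and $u_j = u_{h_j}$,
\[
\chi_{E_j(t)} \to \chi_{E(t)} \text{ in $L^1(\Omega)$ for every $t$} \,, \qquad
u_j \to u \text{ weakly in $L^2(0,t_0;X)$ for every $t_0$} \,.
\]
The sets $E(t) \in \mathscr{E}$ depend continuously on $t$. Summation by parts in the discrete equation
gives~\ref{flow:a} in the limit.

By Fatou's lemma, for almost all $t$ the sequence $u_j(t)$ has a bounded subsequence in $X$. For such
$t$ the set $\rb E(t)$ is $(\HM^n,n)$~rectifiable of class $\cnt{2}$ by~\ref{main:limit}\ref{main:a}.
Let $\mathcal{C}(t)$ be the set of $w \in X$ such that $w = H_\phi(E(t),\cdot)$ almost everywhere on
$\rb E(t)$ and there is a Radon measure $V$ over $\Omega \times \sphere$ with
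\begin{gather*}
\int g \bullet \nu \ud V = \int_{E(t)} \dive g \,, \quad
\int B_\phi(\nu) \bullet \uD g \ud V = \int_{E(t)} \dive(wg)
\quad \text{for $g \in \cnt{1}_c(\Omega,\R^{n+1})$} \,, \\
\int \phi(\nu) \ud V \le \Per_\phi(E_0) - \frac12 \int_0^t \!\! \int_\Omega |\nabla u|^2 \,.
\end{gather*}
The first identity implies $\Per_\phi(E(t)) \le \int \phi(\nu) \ud V$, by convexity of $\phi$. So
\ref{flow:b} and~\ref{flow:c} follow once we show that $u(t) \in \mathcal{C}(t)$ for almost all $t$. The
set $\mathcal{C}(t)$ is convex. It is closed, by continuity of traces on $\cnt{1}$-hypersurfaces and
weak compactness of measures. By~\ref{main:limit}\ref{main:b}, \eqref{eq:limit},
and~\eqref{eq:energy-h}, it contains the weak limit of every weakly convergent subsequence of $u_j(t)$.

The remaining argument is in the spirit of~\cite{Rog05}. Fix $t_0 < \infty$. For a positive integer $N$
let $\alpha_j^N$ be the characteristic function of $\{ t : \|u_j(t)\|_X \le N \}$. Along a subsequence,
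$(\alpha_j^N u_j, \alpha_j^N)$ converges weakly in $L^2(0,t_0; X \times \R)$ to some $(u^N,\alpha^N)$. By
Mazur's lemma, suitable convex combinations of the tails of this sequence converge at almost every $t$.
If $t$ is such a time, $\alpha^N(t) > 0$, and $l \in X^*$, then
\[
l\bigl( u^N(t)/\alpha^N(t) \bigr) \le \limsup_{j \to \infty ,\ \alpha_j^N(t) = 1} l(u_j(t))
\le \sup l[\mathcal{C}(t)] \,.
\]
Hence $u^N(t)/\alpha^N(t) \in \mathcal{C}(t)$ by the Hahn--Banach theorem. Finally, by Chebyshev's
inequality and weak lower semicontinuity,
\[
\int_0^{t_0} \bigl( \|u - u^N\|_X + |1 - \alpha^N| \bigr) \ud t
\le \frac{2}{N} \sup_j \int_0^{t_0} \|u_j\|_X^2 \ud t \,.
\]
Thus a subsequence of $u^N(t)/\alpha^N(t)$ converges to $u(t)$ for almost all $t < t_0$, and
$u(t) \in \mathcal{C}(t)$.
\end{proof}

{\small
\begin{thebibliography}{DGPR26}
\addcontentsline{toc}{section}{References}

\bibitem[All74]{All74} W.~K. Allard. A characterization of the area integrand. In \emph{Symposia
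Mathematica, Vol.~XIV}, 429--444. Academic Press, 1974.

\bibitem[All86]{All86} W.~K. Allard. An integrality theorem and a regularity theorem for surfaces whose
first variation with respect to a parametric elliptic integrand is controlled. \emph{Proc. Sympos. Pure
Math.} 44:1--28, 1986.

\bibitem[AFP00]{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of bounded variation and free
discontinuity problems}. Oxford University Press, 2000.

\bibitem[AM03]{AM03} L.~Ambrosio and S.~Masnou. A direct variational approach to a problem arising in
image reconstruction. \emph{Interfaces Free Bound.} 5:63--81, 2003.

\bibitem[BGT87]{BGT87} E.~Barozzi, E.~Gonzalez, and I.~Tamanini. The mean curvature of a set of finite
perimeter. \emph{Proc. Amer. Math. Soc.} 99:313--316, 1987.

\bibitem[BG89]{BG89} L.~Boccardo and T.~Gallou\"et. Non-linear elliptic and parabolic equations involving
measure data. \emph{J. Funct. Anal.} 87:149--169, 1989.

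\bibitem[BS73]{BS73} H.~Brezis and W.~A. Strauss. Semi-linear second-order elliptic equations in $L^1$.
\emph{J. Math. Soc. Japan} 25:565--590, 1973.

\bibitem[Che96]{Che96} X.~Chen. Global asymptotic limit of solutions of the Cahn--Hilliard equation.
\emph{J. Differential Geom.} 44:262--311, 1996.

\bibitem[DDG18]{DDG18} G.~De~Philippis, A.~De~Rosa, and F.~Ghiraldin. Rectifiability of varifolds with
locally bounded first variation with respect to anisotropic surface energies. \emph{Comm. Pure Appl.
Math.} 71:1123--1148, 2018.

\bibitem[DGPR26]{DGPR26} G.~De~Philippis, L.~Gennaioli, A.~Pigati, and F.~Rindler. Scale-invariant bounds
on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality.
arXiv:2609.34573, 2026.

\bibitem[DM15]{DM15} G.~De~Philippis and F.~Maggi. Regularity of free boundaries in anisotropic
capillarity problems and the validity of Young's law. \emph{Arch. Ration. Mech. Anal.} 216:473--568, 2015.

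\bibitem[DP26]{DP26} G.~De~Philippis and A.~Pigati. Michael--Simon inequality for anisotropic energies
close to the area via multilinear Kakeya-type bounds. arXiv:2601.10647, 2026.

\bibitem[Fed69]{Fed69} H.~Federer. \emph{Geometric measure theory}. Springer, 1969.

\bibitem[FT26]{FT26} B.~Firester and R.~Tsiamis. The anisotropic Michael--Simon inequality.
arXiv:2608.31164, 2026.

\bibitem[GS11]{GS11} H.~Garcke and S.~Schaubeck. Existence of weak solutions for the Stefan problem with
anisotropic Gibbs--Thomson law. \emph{Adv. Math. Sci. Appl.} 21:255--283, 2011.

\bibitem[GT01]{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic partial differential equations of second
order}. Springer, 2001.

\bibitem[HS24]{HS24} S.~Hensel and K.~Stinson. Weak solutions of Mullins--Sekerka flow as a Hilbert space
gradient flow. \emph{Arch. Ration. Mech. Anal.} 248, Paper No.~8, 2024.

\bibitem[KS26]{KS} S.~Kolasi\'nski and M.~Santilli. Perpendicularity and locality for codimension-one
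varifolds with bounded anisotropic mean curvature. arXiv:2603.21983, 2026.

\bibitem[Kra11]{Kra11} C.~Kraus. The degenerate and non-degenerate Stefan problem with inhomogeneous and
anisotropic Gibbs--Thomson law. \emph{European J. Appl. Math.} 22:393--422, 2011.

\bibitem[Luc90]{Luc90} S.~Luckhaus. Solutions for the two-phase Stefan problem with the Gibbs--Thomson law
for the melting temperature. \emph{European J. Appl. Math.} 1:101--111, 1990.

\bibitem[LS95]{LS95} S.~Luckhaus and T.~Sturzenhecker. Implicit time discretization for the mean curvature
flow equation. \emph{Calc. Var. Partial Differential Equations} 3:253--271, 1995.

\bibitem[Men09]{Men09} U.~Menne. Some applications of the isoperimetric inequality for integral varifolds.
\emph{Adv. Calc. Var.} 2:247--269, 2009.

\bibitem[Men13]{Men13} U.~Menne. Second order rectifiability of integral varifolds of locally bounded first
variation. \emph{J. Geom. Anal.} 23:709--763, 2013.

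\bibitem[MS18]{MS18} U.~Menne and C.~Scharrer. An isoperimetric inequality for diffused surfaces.
\emph{Kodai Math. J.} 41:70--85, 2018.

\bibitem[R\"og05]{Rog05} M.~R\"oger. Existence of weak solutions for the Mullins--Sekerka flow. \emph{SIAM
J. Math. Anal.} 37:291--301, 2005.

\bibitem[Sch01]{Sch01} R.~Sch\"atzle. Hypersurfaces with mean curvature given by an ambient Sobolev
function. \emph{J. Differential Geom.} 58:371--420, 2001.

\bibitem[Sch04]{Sch04} R.~Sch\"atzle. Quadratic tilt-excess decay and strong maximum principle for
varifolds. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 3:171--231, 2004.

\bibitem[Zie89]{Zie89} W.~P. Ziemer. \emph{Weakly differentiable functions}. Springer, 1989.

\end{thebibliography}
}

\end{document}
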